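# Small points in fields generated by radicals of all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rémond conjectured that the only points of small Weil height in a field generated by a multiplicative group of finite rank are the obvious ones. This was known only when the orders of the radicals involve finitely many primes. We prove the first cases involving infinitely many primes. For example, every nonzero element of $\mathbb Q(2^{1/2},2^{1/3},2^{1/4},\dots)$ of height at most $1/125$ is $\pm2^q$ with $q\in\mathbb Q$. We also prove the conjectured bound on the ring generated by any division group of finite rank, a conjecture of Plessis on elements of bounded length, and an absolute height bound for arbitrary sums of roots of integers.

## 1. Introduction

Let $h$ be the absolute logarithmic Weil height and $\mu$ the group of all roots of unity. For a subgroup $\Gamma\subset\overline{\mathbb Q}^*$ put $\Gamma^{1/n}=\{x:x^n\in\Gamma\}$ and $\Gamma_{\rm div}=\bigcup_n\Gamma^{1/n}$. We say that *the small points of $X$ lie in $Y$* if there is $c>0$ such that every nonzero $\alpha\in X$ with $h(\alpha)<c$ belongs to $Y$.

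**Conjecture** (Rémond [Ré, Conjecture 3.4], in the form of [CDPT, Conjecture 0.1]). *Let $k$ be a number field and $\Delta\subset\overline{\mathbb Q}^*$ a subgroup of finite rank. Then the small points of $k(\Delta)$ lie in $\Delta_{\rm div}$.*

### Previous results

The case of rank zero is due to Amoroso and Dvornicich [ADv] and to Amoroso and Zannier [AZ]. Amoroso [Am] obtained the first cases with nontrivial small points, for the $\ell$-power roots of one integer and a single prime $\ell$. Plessis [Pl1] extended this to number fields.

The strongest result is due to Conti, Del Corso, Plessis and Terracini [CDPT]. They allow $\Delta$ to be generated by $\mu$ and the groups $\Gamma^{1/n}$, where $\Gamma$ is finitely generated and the prime factors of $n$ lie in a **finite** set $S$. They assume that, for all but at most one $\ell\in S$, the group $\Gamma$ consists of units at some place above $\ell$.

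These proofs use congruences at $\ell$, and their bounds are not uniform in $\ell$. In $\mathbb Q(2^{1/N})$ with $N$ arbitrary, the theorem of Amoroso and David [ADa] applied to $(2^{1/N},\alpha)$ gives only $h(\alpha)\gg(\log 3N)^{-\kappa}$, for some constant $\kappa$.

Plessis [Pl2] proposed to attack the conjecture through the distribution of the conjugates of a small point over $k(\mu)$. Such sets are not Galois stable over a fixed number field. Amoroso and Plessis [AP] proved that arbitrary large finite sets of small mean height are equidistributed on average.

### New results

Throughout the paper,
$$c_0=\frac{\log 2}{48}=0.01444\ldots$$

**Theorem 1.** *Let $\alpha$ be a nonzero element of the real field $\mathbb Q(2^{1/2},2^{1/3},2^{1/4},\dots)$. Then either $\alpha=\pm2^q$ with $q\in\mathbb Q$, or $h(\alpha)>1/125$.*

**Theorem 2.** *Let $\Delta\subset\overline{\mathbb Q}^*$ have finite rank, and let $\Gamma\subset\Delta$ be a finitely generated subgroup of the same rank. Suppose that for all but finitely many primes $\ell$, the $\ell$-torsion subgroup of $\Delta/\Gamma$ is cyclic. Then Rémond's conjecture holds for $\Delta$ and every number field $k$.*

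Theorem 2 covers the following fields.

* The field $k(a^{1/2},a^{1/3},\dots)$, for any $a\in k^*$ and any compatible system of roots.
* The fields of [CDPT] described above, with no hypothesis on units. This includes the field generated by $\mu$ and all $(pq)^n$-th roots of two primes $p$ and $q$, which is left open there.
* Mixtures of these. At finitely many primes one may take all roots of $\Gamma$. At every other prime $\ell$ one may take either the $\ell$-power roots of unity, or compatible $\ell$-power roots of an element of $\Gamma$ depending on $\ell$.

The next two theorems have no cyclicity hypothesis. The first does not even require finite rank.

**Theorem 3.** *Let $\alpha=\rho_1+\dots+\rho_n$, where each $\rho_j\in\mathbb C$ has a positive power in $\mathbb Z$. Then either $\alpha$ itself has a positive power in $\mathbb Z$, or $h(\alpha)\ge c_0$.*

**Theorem 4.** *Let $k$ be a number field, $\Gamma\subset k^*$ a finitely generated subgroup, and $K=k(\mu)$. The small points of each of the following sets lie in $\Gamma_{\rm div}$:*

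*(a) the ring $\mathcal O_K[\Gamma_{\rm div}]$, whose fraction field is $k(\Gamma_{\rm div})$;*

*(b) for fixed $\lambda$, the set of sums $b_1\gamma_1+\dots+b_\lambda\gamma_\lambda$ with $b_j\in K$ and $\gamma_j\in\Gamma_{\rm div}$.*

Part (b) proves the second of the two conjectures to which Plessis reduced Rémond's conjecture [Pl2, §1.2]. He proved it when all conjugates of the elements of $\Gamma$ lie on the unit circle.

All four theorems come from a rigidity principle. Its simplest form assumes, as in [AP], a small mean height and no Galois stability.

**Theorem 5.** *Let $\ell$ be a prime, and let $f\in\overline{\mathbb Q}[x]$ have no zero in $\mu_\ell$. Suppose that the coefficients of $f$ are integral at all places above $\ell$, and that*
$$\bar h(f):=\frac1\ell\sum_{\zeta\in\mu_\ell}h(f(\zeta))<c_0 .$$
*Then $f$ agrees with a monomial $cx^j$ at all but at most $12\,\bar h(f)\,\ell$ points of $\mu_\ell$.*

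The case $\bar h(f)=0$ is essentially Higman's theorem on torsion units of abelian group rings [Hi]. For the proof, we show that a matrix of small height has few nonzero minors. For the matrix of multiplication by $f$, this forces $f$ to be a monomial times a rational function of low degree. The same holds for $f(x^2),f(x^4),\dots$, and that is possible only if the rational function is a monomial.

**What is not proved.** The full conjecture remains open, even for $\mathbb Q(\mu,2^{1/2},2^{1/3},\dots)$. The integers of $\mathbb Q(\zeta_\ell,2^{1/\ell})$ can have large denominators at $\ell$ when written in terms of radicals. Some control of these denominators is necessary in Theorem 5, as the function $\zeta_\ell^i\mapsto\zeta_\ell^{i^2}$ shows.

### Results used

Besides standard algebraic number theory, we use Sen's theorem, stated in §6, and the following two facts.

* [ADv] If $\beta\in\mathbb Q(\mu)^*\setminus\mu$, then $h(\beta)\ge(\log5)/12$.
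* [AZ] For every number field $k$, the small points of $k(\mu)$ lie in $\mu$.

Theorems 1 and 5 use none of these three results.

We say that an automorphism $\sigma$ *fixes $\alpha$ modulo torsion* if $\sigma\alpha/\alpha\in\mu$. For given $\alpha\ne0$, these $\sigma$ form an open subgroup of the Galois group.

## 2. Matrices of small height

Let $E$ be a number field. For a place $v$ of $E$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $n_v=[E_v:\mathbb Q_v]/[E:\mathbb Q]$. For an invertible $n\times n$ matrix $C$ over $\overline{E_v}$, define
$$N_v(C)=\max_{0\le d\le n}\big\|\textstyle\bigwedge^dC\big\|_v\ \ge1 .$$
The operator norms are taken for the Euclidean norm if $v\mid\infty$ and for the maximum norm otherwise, in the standard bases. We use four properties.

* **(N1)** $N_v(CC')\le N_v(C)N_v(C')$.
* **(N2)** $N_v(C)=1$ if $v\mid\infty$ and $C$ is unitary, or if $v$ is finite and $C$ has integral entries.
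* **(N3)** $N_v(\operatorname{diag}(c_i))=\prod_i\max(1,|c_i|_v)$.
* **(N4)** If $v$ is finite and $C^{-1}$ has integral entries, then $N_v(C)=|\det C|_v$.

The first three are immediate, and the fourth follows from them and the Smith normal form. For $C\in \mathrm{GL}_n(E)$ put
$$H(C)=\sum_vn_v\log N_v(C).$$
This does not change when $E$ is enlarged. For a set $I$ of indices, let $V_I\subset\overline{\mathbb Q}^n$ be the corresponding coordinate subspace.

**Lemma 6.** *Let $C\in\mathrm{GL}_n(\overline{\mathbb Q})$ and $m=\lfloor2H(C)/\log2\rfloor$. For every $I$ there is $J$ with $|J|=|I|$ and*
$$\dim(CV_I\cap V_J)\ge|I|-m .$$

*Proof.* Let $d=|I|$, and let $C_I$ be the $n\times d$ matrix formed by the columns indexed by $I$. Let $D_1,\dots,D_b$ be its nonzero $d\times d$ minors. They are the nonzero coordinates of the image of a standard basis vector under $\bigwedge^dC$.

At a finite place, $|D_i|_v\le N_v(C)$. At an infinite place, $\sum_i|D_i|_v^2\le N_v(C)^2$, so the inequality of arithmetic and geometric means gives
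$$\frac1b\sum_i\log|D_i|_v\le\log N_v(C)-\frac12\log b .$$
The product formula for $D_1\cdots D_b$ now yields $\log b\le2H(C)$.

Choose a set $J$ of $d$ rows with nonzero minor. Multiply $C_I$ on the right by the inverse of this block, so that the rows in $J$ form an identity matrix. Let $T$ be the matrix formed by the other rows, and let $r$ be its rank.

The $d\times d$ minors of the new matrix are, up to sign, the minors of $T$ of all sizes, including the empty minor. Exactly $b$ of them are nonzero. Fix $r$ independent columns of $T$. Each subset of these is the column set of a nonzero minor of $T$. Hence $2^r\le b$, so $r\le m$. Finally, $CV_I\cap V_J\cong\ker T$ has dimension $d-r$. ∎

## 3. Rigidity

Let $\ell$ be a prime and $\mathcal A=\overline{\mathbb Q}[x]/(x^\ell-1)$, with basis $x^i$, $i\in\mathbb Z/\ell\mathbb Z$. An element $f$ is invertible exactly when it has no zero in $\mu_\ell$. In that case let $C_f$ be the matrix of multiplication by $f$, and put $H(f)=H(C_f)$.

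**Proposition 7.** *If $f\in\mathcal A^*$ and $H(f)<c_0\ell$, then there are $c\in\overline{\mathbb Q}^*$ and $j\in\mathbb Z$ such that $f(\zeta)=c\zeta^j$ for all $\zeta\in\mu_\ell$, with at most $8H(f)/\log2<\ell/6$ exceptions.*

*Proof.* Put $m=\lfloor2H(f)/\log2\rfloor$. The hypothesis gives $24m<\ell$.

*Step 1. There are nonzero polynomials $P,Q$ of degree at most $4m$, and an integer $s$, such that $fQ=x^sP$ in $\mathcal A$.*

Apply Lemma 6 with $I=\{0,\dots,4m\}$. We obtain $J$ with $|J|=4m+1$ such that $U=fV_I\cap V_J$ has dimension at least $3m+1$.

For $0\le i\le2m$, both $U$ and $x^iU$ lie in $fV_{\{0,\dots,4m+i\}}$, which has dimension $4m+1+i$. Their intersection lies in $V_{J\cap(J+i)}$. Therefore
$$|J\cap(J-i)|=|J\cap(J+i)|\ge2(3m+1)-(4m+1+i)=2m+1-i .$$
Summing over the shifts, the number of pairs $(j,j')\in J^2$ with $j'-j\in\{-2m,\dots,2m\}$ is at least
$$(2m+1)^2>m\,|J| .$$
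So for some $j\in J$ the set $J'=J\cap\{j-2m,\dots,j+2m\}$ has more than $m$ elements.

Since $U$ has codimension at most $m$ in $V_J$, the space $U\cap V_{J'}$ is nonzero. A nonzero element of it has both the form $fQ$ and the form $x^{j-2m}P$, with $\deg P,\deg Q\le4m$. This proves Step 1.

If $m=0$, then $f$ is a monomial and we are done. So we may assume $m\geq1$, and then $\ell$ is odd.

*Step 2. If $F,G$ are nonzero polynomials of degree less than $\ell/2$ and $F=x^sG$ in $\mathcal A$, then the rational function $F/G$ is a power of $x$.*

After removing powers of $x$, assume $F(0)G(0)\ne0$ and $0\le s<\ell$. The coefficient of $x^s$ in $F$ is then $G(0)\ne0$, so $s<\ell/2$. Thus $x^sG$ has degree less than $\ell$, and $F=x^sG$ as polynomials.

*Step 3. Conclusion.*

For $u\in(\mathbb Z/\ell\mathbb Z)^*$, the automorphism $x\mapsto x^u$ permutes the basis of $\mathcal A$. Hence $H(f(x^u))=H(f)$. By Step 1, choose for each $u$ a relation
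$$f(x^u)Q_u(x)=x^{s_u}P_u(x)\quad\text{in }\mathcal A,\qquad\deg P_u,\deg Q_u\le4m,$$
with $P_u,Q_u\neq0$. Put $R_u=P_u/Q_u\in\overline{\mathbb Q}(x)$.

Substitute $x^2$ for $x$ in the relation for $u$, and compare with the relation for $2u$. This gives
$$x^{s_{2u}}P_{2u}(x)Q_u(x^2)=x^{2s_u}P_u(x^2)Q_{2u}(x)\quad\text{in }\mathcal A .$$
Apart from the displayed powers of $x$, both sides have degree at most $12m<\ell/2$. By Step 2, $R_{2u}(x)/R_u(x^2)$ is a power of $x$.

Let $z(u)$ be the number of zeros and poles of $R_u$ in $\overline{\mathbb Q}^*$. We have shown that $z(2u)=2z(u)$. Since $2^{\ell-1}\equiv1\pmod\ell$, it follows that $z(1)=2^{\ell-1}z(1)$, so $z(1)=0$.

Thus $R_1$ is a monomial. Hence $f$ agrees with a monomial at every $\zeta\in\mu_\ell$ with $Q_1(\zeta)\ne0$. There are at most $4m$ other points. ∎

We now compare $H(f)$ with the mean height. Work over a number field containing $\mu_\ell$ and the coefficients of $f$, and put
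$$\Pi_v(f)=\prod_{\zeta\in\mu_\ell}\max(1,|f(\zeta)|_v),\qquad\text{so that}\qquad\sum_vn_v\log\Pi_v(f)=\ell\,\bar h(f).$$

**Lemma 8.** *Let $f\in\mathcal A^*$.*

*(i) If $v$ is infinite, or finite and not above $\ell$, then $N_v(C_f)=\Pi_v(f)$.*

*(ii) If $v\mid\ell$ and the coefficients of $f$ are $v$-integral, then $N_v(C_f)=\Pi_v(f)=1$.*

*(iii) If $v\mid\ell$ and $f$ has at most $\lambda\le\ell/2$ nonzero coefficients, then $N_v(C_f)\le\ell^{\lambda^2}\Pi_v(f)^2$.*

*Proof.* (i) The matrix $(\zeta_\ell^{ij})_{i,j}$ conjugates $C_f$ to $\operatorname{diag}(f(\zeta))$. At an infinite place it is a scalar multiple of a unitary matrix. At a finite place not above $\ell$, it and its inverse are integral. Apply (N1)–(N3).

(ii) This follows from (N2).

(iii) We use the classical computation behind Chebotarëv's theorem on minors of the Fourier matrix. We may assume that $f$ has exactly $\lambda$ terms, with exponents $0\le e_1<\dots<e_\lambda<\ell$. For distinct $\eta_1,\dots,\eta_\lambda\in\mu_\ell$,
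$$\det(\eta_i^{e_j})=\mathfrak s(\eta_1,\dots,\eta_\lambda)\prod_{i<j}(\eta_j-\eta_i),$$
where $\mathfrak s$ is a Schur polynomial. It has integer coefficients, and $\mathfrak s(1,\dots,1)=\prod_{i<j}(e_j-e_i)/(j-i)$ is prime to $\ell$. So the determinant has absolute value $\ell^{-\binom\lambda2/(\ell-1)}\ge\ell^{-\lambda^2/\ell}$.

Let $B$ be the largest absolute value of a coefficient of $f$. By Cramer's rule, any $\lambda$ points of $\mu_\ell$ include one with $|f(\zeta)|_v\ge\ell^{-\lambda^2/\ell}B$. So this inequality holds for at least $\ell/2$ points. Consequently
$$N_v(C_f)\le\max(1,B)^\ell\le\ell^{\lambda^2}\max(1,\ell^{-\lambda^2/\ell}B)^\ell\le\ell^{\lambda^2}\Pi_v(f)^2 .\qquad∎$$

**Proof of Theorem 5.** By Lemma 8(i) and (ii), $H(f)=\ell\,\bar h(f)$. Apply Proposition 7 and note that $8/\log2<12$. ∎

## 4. Sums of radicals

**Proposition 9.** *Let $\ell$ be a prime and $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu))$. Let $\alpha=\alpha_1+\dots+\alpha_\lambda\ne0$, where $\sigma\alpha_j=\xi_j\alpha_j$ with roots of unity $\xi_j$ of $\ell$-power order. Then $\sigma$ fixes $\alpha$ modulo torsion in each of the following cases:*

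*(a) $h(\alpha)<c_0$, and every $\alpha_j$ is integral at all places above $\ell$;*

*(b) $h(\alpha)<c_0/4$ and $\lambda^2\log\ell\le c_0\ell/2$.*

*Proof.* Suppose not. Some $\sigma^{\ell^i}$ fixes $\alpha$. Replacing $\sigma$ by a suitable power, we may assume that $\sigma^\ell$ fixes $\alpha$ modulo torsion while $\sigma$ does not. Grouping terms, we may also assume that the $\xi_j$ are distinct and the $\alpha_j$ are nonzero. The hypotheses are preserved.

The $\alpha_j$ are now linearly independent over $\mathbb Q(\mu)$, being eigenvectors with distinct eigenvalues. Since $\sigma^\ell\alpha/\alpha\in\mu$, all the $\xi_j^\ell$ are equal. Write $\xi_j=\xi_1\zeta_\ell^{e_j}$ and put $f=\sum_j\alpha_jx^{e_j}$. Then
$$f(\zeta_\ell^i)=\xi_1^{-i}\sigma^i\alpha ,$$
so $f\in\mathcal A^*$ and $\bar h(f)=h(\alpha)$.

By Lemma 8, $H(f)=\ell h(\alpha)$ in case (a), and $H(f)\le2\ell h(\alpha)+\lambda^2\log\ell$ in case (b). In both cases $H(f)<c_0\ell$, so Proposition 7 applies. Fewer than half of the points are exceptional, so for some $i$ neither $\zeta_\ell^i$ nor $\zeta_\ell^{i+1}$ is exceptional. Then $\sigma^i(\sigma\alpha/\alpha)\in\mu$, a contradiction. ∎

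**Proof of Theorem 3.** Assume that $\alpha$ and all the $\rho_j$ are nonzero, and that $h(\alpha)<c_0$. Put $K=\mathbb Q(\mu)$.

The finite group $\operatorname{Gal}(K(\rho_1,\dots,\rho_n)/K)$ acts on each $\rho_j$ by a character. It is generated by elements of prime power order, so by Proposition 9(a) it also acts on $\alpha$ by a character. This must be the character of some $\rho_j$. Hence $\alpha=\beta\rho_j$ with $\beta\in K$.

For $\tau\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, the number $\tau\alpha/\alpha=(\tau\beta/\beta)(\tau\rho_j/\rho_j)$ lies in $K$. Its height is at most $2h(\alpha)<(\log5)/12$, so it is a root of unity by [ADv]. Thus a positive power of $\alpha$ is rational. It is also an algebraic integer. ∎

## 5. Radical extensions: bounds uniform in the prime

To treat all elements of a radical extension, we measure how far the radicals are from spanning its ring of integers.

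Let $F/\mathbb Q_\ell$ be a finite extension and $a\in\mathcal O_F^*$. Let $R=\mathcal O_F[X]/(X^\ell-a)$, and let $\widetilde R$ be its integral closure in $R\otimes F$. If $P$ is the matrix of the inclusion $R\subset\widetilde R$ in any $\mathcal O_F$-bases, put
$$\iota(F,a)=|\det P|^{-1},\qquad\text{where }|\ell|=1/\ell .$$

**Lemma 10.** *Let $E$ be a number field, and let $s$ satisfy $s^\ell=a\in E$ and $[E(s):E]=\ell$. Let $\alpha=\beta\gamma$ with $\beta\in E(s)^*$ and $\gamma\in(E^*)_{\rm div}$. Suppose that $a$ and $\gamma$ are units at all places above $\ell$, and put $\iota=\max_{v\mid\ell}\iota(E_v,a)$. If*
$$h(\alpha)+\frac{\log\iota}{\ell}<c_0,$$
*then $\beta\in E^*s^{\mathbb Z}$.*

*Proof.* Write $\beta=g(s)$ with $g\in E[X]$, and put $f(x)=\gamma g(sx)$. Given $\zeta\in\mu_\ell$, choose $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/E)$ with $\sigma s=\zeta s$. Then
$$f(\zeta)=\gamma\,\sigma\beta=(\gamma/\sigma\gamma)\,\sigma\alpha ,$$
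and $\gamma/\sigma\gamma\in\mu$. So $f\in\mathcal A^*$ and $\bar h(f)=h(\alpha)$.

Let $w$ be a place above $\ell$ of $E(\mu_\ell,s,\gamma)$, and let $v$ be its restriction to $E$. Let $M$ be the matrix of multiplication by $\beta$ in the basis $(s^i)$, and let $D=\operatorname{diag}(s^i)$. Then $C_f=\gamma DMD^{-1}$. As $s$ and $\gamma$ are units at $w$, we get $N_w(C_f)\le N_v(M)$.

The ring $\widetilde R$ attached to $(E_v,a)$ is a product of discrete valuation rings. Write $\beta=\beta_1/\beta_2$ with $\beta_1,\beta_2\in\widetilde R$, where in each factor one of $\beta_1,\beta_2$ equals $1$. Let $M_1,M_2$ be their multiplication matrices in a basis of $\widetilde R$. Then
$$M=P^{-1}M_1M_2^{-1}P,$$
the matrices $P,M_1,M_2$ are integral, and $|\det M_2|_v^{-1}=\Pi_w(f)$. By (N1), (N2) and (N4),
$$N_w(C_f)\le\iota\,\Pi_w(f).$$

Together with Lemma 8(i), this gives $H(f)\le\ell h(\alpha)+\log\iota<c_0\ell$. By Proposition 7, $f(\zeta)=c\zeta^j$ for at least two values of $\zeta$. So two distinct $E$-embeddings of $E(s)$ agree on $\beta s^{-j}$. Since the degree is prime, $\beta s^{-j}\in E$. ∎

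**Lemma 11.** *Let $\ell$ be odd and $F/\mathbb Q_\ell$ finite and unramified. Let $a\in\overline F$ be a unit with $a^{\ell^j}\in F$ for some $j\ge0$. Then $\iota(F(a),a)=1$, unless $a$ is the $\ell$-th power of an element of $F$. In that case $\iota(F,a)=\ell$.*

*Proof.* The Teichmüller representative of $a$ lies in $F$ and is an $\ell$-th power there. Dividing by it, we may assume $|a-1|<1$. Call such a number $a$ *good* if $a-1$ is a uniformizer of $F(a)$.

If $a$ is good, then $(1+Y)^\ell-a$ is an Eisenstein polynomial over $F(a)$. Hence $\iota(F(a),a)=1$, and every $\ell$-th root of $a$ is good.

If $a\in F$ is not good, then $a\in1+\ell^2\mathcal O_F$, so $a=b^\ell$ with $b\in1+\ell\mathcal O_F$. An $\ell$-th root $\zeta b$ of $a$ lies in $F$ if $\zeta=1$, and is good otherwise.

By induction on $j$, therefore, $a$ is good or lies in $F$. It remains to treat $a=b^\ell$ with $b\in F$. Then $R\cong\mathcal O_F[X]/(X^\ell-1)$ and $\widetilde R\cong\mathcal O_F\times\mathcal O_F[\zeta_\ell]$. The quotient is $\mathcal O_F/\ell\mathcal O_F$, so $\iota(F,a)=\ell$. ∎

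We shall use the numerical inequality
$$\frac1{125}+\frac{\log\ell}{\ell}<c_0\qquad\text{for }\ell\ge1093. \tag{1}$$
It holds because $(\log1093)/1093<0.00641$.

**Proof of Theorem 1.** Suppose $h(\alpha)\le1/125$. Write $\alpha=\beta\gamma$ with $\gamma=2^q$, $q\in\mathbb Q$, and $\beta\in\mathbb Q(2^{1/N})$, choosing $N$ as small as possible.

Suppose $N>1$. Let $\ell$ be a prime factor of $N$, and put $s=2^{1/N}$ and $E=\mathbb Q(s^\ell)$. We show that $\beta\in E^*s^{\mathbb Z}$, which contradicts the minimality of $N$.

*Case $\ell$ odd.* Let $N'$ be the prime-to-$\ell$ part of $N$. The field $\mathbb Q(2^{1/N'})$ is unramified at $\ell$, so Lemma 11 applies over its completions, with $a=s^\ell$. It gives $\iota\le\ell$. It gives $\iota=1$ unless $2$ is an $\ell$-th power in an unramified extension of $\mathbb Q_\ell$.

That exceptional case forces $2^{\ell-1}\equiv1\pmod{\ell^2}$. The least such (Wieferich) prime is $1093$. By (1), Lemma 10 applies in all cases.

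*Case $\ell=2$.* Write $\beta=b_0+b_1s$ with $b_i\in E$, and put $f=\gamma b_0+\gamma b_1sx$. As in Lemma 10, $\bar h(f)=h(\alpha)$.

The prime $2$ is totally ramified in $\mathbb Q(s)$, with uniformizer $s$. So at a place $w\mid2$ the two coefficients of $f$ have different absolute values. If $B$ is the larger one, then $|f(\pm1)|_w=B$ and $N_w(C_f)\le\max(1,B)^2=\Pi_w(f)$. Hence $H(f)\le2h(\alpha)$, and Proposition 7 shows that $f$ is a monomial.

Thus $N=1$, and $\alpha=\pm2^{q'}u/v$ with coprime odd positive integers $u,v$. Since $h(\alpha)\ge\log\max(u,v)$, we get $u=v=1$. ∎

The same argument gives a bound independent of the base field.

**Proposition 12.** *Let $k$ be a number field and $\ell\ge1093$ a prime unramified in $k$. Let $t$ be a unit at all places above $\ell$, with $t^{\ell^j}\in k$ for some $j$. If $\alpha\in k(t)^*$ and $h(\alpha)\le1/125$, then $\alpha\in k(\mu)^*t^{\mathbb Z}$.*

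*Proof.* Put $K=k(\mu)$. Suppose that $\alpha=\beta t^i$ with $\beta\in k(s)$, where $s=t^{\ell^\nu}$. This holds for $\nu=0$. If $s\in K$, we are done.

Otherwise $K(s)/K$ is a nontrivial cyclic Kummer extension of $\ell$-power degree, so $[K(s):K(s^\ell)]=\ell$. Hence $s$ has degree $\ell$ over $E=k(s^\ell)$. By Lemma 11, inequality (1) and Lemma 10, we have $\beta\in E^*s^{\mathbb Z}$. So we may replace $\nu$ by $\nu+1$. The process stops at the latest when $\nu=j$. ∎

## 6. A fixed prime

From now on, $k$ is a number field and $\Gamma\subset k^*$ is generated by $\gamma_1,\dots,\gamma_r$. Put
$$K=k(\mu),\qquad\Omega=k(\Gamma_{\rm div}),\qquad A=\operatorname{Gal}(\Omega/K).$$
The abelian group $A$ is the product of its pro-$\ell$ Sylow subgroups $A_\ell$. An element of $A_\ell$ multiplies each element of $\Gamma_{\rm div}$ by a root of unity of $\ell$-power order. It fixes $\Gamma^{1/n}$ pointwise when $\ell\nmid n$.

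The finitely many primes not covered by §§4–5 are handled by the next proposition. Its proof follows the strategy of [Am] and [CDPT]. The additional point is that the ramification estimate survives arbitrary tame extensions, which removes the hypothesis on units in [CDPT].

We use the following theorem. Ramification groups are numbered as in [Se, Chapter IV].

**Sen's theorem** [Sen]. *Let $F$ be a complete discretely valued field of characteristic $0$, with perfect residue field of characteristic $\ell$ and absolute ramification index $e_F$. Suppose that the Galois group $I$ of a totally ramified Galois extension of $F$ is an infinite closed subgroup of $\mathrm{GL}_d(\mathbb Z_\ell)$. Let $I_n$ be its subgroup of matrices congruent to $1$ modulo $\ell^n$, and let $I^u$ be its ramification groups in the upper numbering. Then there is $\kappa\geq0$ such that, for all large $n$,*
$$I^{ne_F+\kappa}\subset I_n\subset I^{ne_F-\kappa}.$$

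**Proposition 13.** *For every prime $\ell$ there are $c_\ell>0$ and an open subgroup $A'_\ell\subset A_\ell$ that fixes modulo torsion every $\alpha\in\Omega^*$ with $h(\alpha)<c_\ell$.*

*Proof.* A finite extension of $k$ inside $\Omega$ replaces $A_\ell$ by an open subgroup, so we may assume $\Gamma^{1/\ell^2}\subset k$. Put
$$k_n=k(\Gamma^{1/\ell^n}),\qquad k_\infty=\bigcup_nk_n,\qquad G=\operatorname{Gal}(k_\infty/k),\qquad G_n=\operatorname{Gal}(k_\infty/k_n).$$
The action on compatible systems of $\ell$-power roots of $1,\gamma_1,\dots,\gamma_r$ embeds $G$ in $\mathrm{GL}_{r+1}(\mathbb Z_\ell)$ by
$$g\mapsto\begin{pmatrix}\chi(g)&*\\0&1_r\end{pmatrix},$$
where $\chi$ is the cyclotomic character. The subgroup $G_n$ consists of the matrices congruent to $1$ modulo $\ell^n$. Thus $G=G_2$ is a pro-$\ell$ group, $G_n^\ell\subset G_{n+1}$, and $[G_n:G_{n+1}]\le\ell^{r+1}$.

Let $L=k(\Gamma^{1/N}:\ell\nmid N)$ and $L_n=Lk_n$, so that $\Omega=\bigcup_nL_n$. By restriction, identify $\operatorname{Gal}(\Omega/L)$ with a closed normal subgroup $G'$ of $G$.

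Fix an embedding $\Omega\subset\overline{\mathbb Q}_\ell$. Let $I\subset G$ be the inertia group and $I_n=I\cap G_n$. Since $L/k$ is tamely ramified above $\ell$ and $G$ is pro-$\ell$, we have $I\subset G'$. Under our identification, $I$ is the wild inertia group of $\Omega/k$.

*Step 1. There is $e\ge1$ such that, for all $n>e$, the closed normal subgroup $\mathcal N$ of $G$ generated by $I_{n-e}$ contains $G_{n-1}$.*

The group $\chi(I)$ is infinite. Choose $\sigma_0\in I$ with $\chi(\sigma_0)\ne1$, and put $a=v_\ell(\chi(\sigma_0)-1)\ge2$. The kernel $B$ of $\chi$ is a closed subgroup of $\mathbb Z_\ell^r$. By the theory of elementary divisors, there is $b\ge0$ with $B\cap G_{i+b}\subset B^{\ell^i}$ for all $i\geq0$.

Put $e=2a+b+1$, $j=n-e$ and $\sigma=\sigma_0^{\ell^j}\in I_j$. Then $v_\ell(\chi(\sigma)-1)=j+a$. For $\tau\in B$ we have $\sigma\tau\sigma^{-1}\tau^{-1}=\tau^{\chi(\sigma)-1}$. Hence
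$$\mathcal N\supset B^{\ell^{j+a}}\supset B\cap G_{j+a+b}.$$
If $g\in G_{n-1}=G_{j+2a+b}$, then $\chi(g)=\chi(\sigma)^z$ with $z\in\ell^{a+b}\mathbb Z_\ell$. So $g\sigma^{-z}\in B\cap G_{j+a+b}$, and $g\in\mathcal N$. This proves Step 1.

In particular, for $n>e$ we have $G_{n-1}\subset G'$, and so $G_{n-1}=\operatorname{Gal}(\Omega/L_{n-1})$.

*Step 2. There are $\rho<1$ and $n_0>e$ such that*
$$|\sigma x/x-1|\le\rho\qquad\text{for all }n>n_0,\ \sigma\in I_{n-e},\ x\in L_n^*. \tag{2}$$

Let $F$ be the completion of the maximal unramified extension of the $\ell$-adic completion of $k$. Put $F_n=Fk_n$, so that $\operatorname{Gal}(F_n/F)=I/I_n$.

Let $n$ be large and $u=(n-e)e_F-\kappa$. By Sen's theorem, $I_{n-e}\subset I^u$ and $I^{u-1}\subset I_{n-e'}$, for a positive integer $e'$ independent of $n$. The Herbrand function of $F_n/F$ therefore satisfies
$$\psi(u)=\int_0^u[I:I^yI_n]\,dy\ \ge\ [I:I_{n-e'}]\ \ge\ \ell^{-(r+1)e'}[F_n:F].$$
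Let $\pi$ be a uniformizer of $F_n$. For $\sigma\in I_{n-e}$ we obtain $|\sigma\pi/\pi-1|\le|\pi|^{\psi(u)}\le\rho$, with $\rho<1$ independent of $n$.

Now let $x\in L_n^*$. It lies in a tame extension of $F_n$, which has the form $F_n(\varpi)$ with $\varpi^N=\pi$ and $\ell\nmid N$. Extend $\sigma$ to an element of the wild inertia group of $F$. Then $|\sigma\varpi/\varpi-1|<1$ and $(\sigma\varpi/\varpi)^N=\sigma\pi/\pi$. Hence
$$|\sigma\varpi/\varpi-1|=|\sigma\pi/\pi-1|\le\rho .$$
Since $x$ is a power of $\varpi$ times a unit of $\mathcal O_F[\varpi]$, this gives (2).

*Step 3. Descent.*

Put $\theta=\ell^{-(r+1)e}/[k:\mathbb Q]$. Choose a power $q$ of $\ell$ such that $|z-1|\le\rho$ implies $|z^q-1|\le4^{-1/\theta}$ in $\overline{\mathbb Q}_\ell$. Put $c_\ell=(\log2)/(2q)$.

Suppose that $h(\alpha)<c_\ell$ and $\alpha=\beta\gamma$, with $\beta\in L_n^*$, $\gamma\in\Gamma_{\rm div}$ and $n>n_0$. We show that $n$ can be lowered by one.

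Let $\sigma\in I_{n-e}$ and $y=\sigma\beta/\beta$. Then $h(y)=h(\sigma\alpha/\alpha)\le2h(\alpha)$. The conjugates of $\sigma$ lie in $G'\cap G_{n-e}$, so they have at most $\ell^{(r+1)e}$ distinct restrictions to $L_n$. Thus the centralizer of $\sigma$ in $\operatorname{Gal}(L_n/k)$ has index at most $\ell^{(r+1)e}$.

For $g$ in this centralizer, $gy=\sigma(g\beta)/g\beta$. By (2), a proportion at least $\theta$ of the $\mathbb Q$-conjugates $y'$ of $y$ satisfy $|y'-1|\le\rho$. If $y^q\ne1$, this gives
$$\log4\le h(y^q-1)\le\log2+q\,h(y)<\log4,$$
which is impossible. So $\sigma$ fixes $\beta$ modulo torsion.

The same argument applies to every $k$-conjugate of $\alpha$. Hence every conjugate of $\sigma$ fixes $\beta$ modulo torsion. By Step 1, so does every $g\in G_{n-1}$.

For such $g$ put $\xi=g\beta/\beta\in\mu$. Since $g^\ell\in G_n$ fixes $\beta$, we have $\xi\cdot g\xi\cdots g^{\ell-1}\xi=1$. Now $g$ fixes the roots of unity of order prime to $\ell$, and $1+\chi(g)+\dots+\chi(g)^{\ell-1}\equiv\ell\pmod{\ell^2}$. It follows that $\xi^\ell=1$.

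Thus $\beta^\ell\in L_{n-1}$. Kummer theory for $L_n=L_{n-1}(\Gamma^{1/\ell^n})$ gives $\beta\in L_{n-1}^*\Gamma^{1/\ell^n}$, as required.

By induction, $\alpha\in L_{n_0}^*\Gamma_{\rm div}$. The group $A_\ell$ fixes $L$, so we may take for $A'_\ell$ its subgroup fixing $k_{n_0}$. ∎

## 7. Proofs of Theorems 2 and 4

We keep the notation of §6.

**Lemma 14.** *Let $S$ be a finite set of primes. There is $c>0$ with the following property. If $\alpha\in\Omega^*$ has $h(\alpha)<c$, and $A_\ell$ fixes $\alpha$ modulo torsion for every $\ell\notin S$, then $\alpha\in\Gamma_{\rm div}$.*

*Proof.* Take $c\le c_\ell$ for all $\ell\in S$. By Proposition 13, the open subgroup
$$A'=\prod_{\ell\in S}A'_\ell\times\prod_{\ell\notin S}A_\ell$$
acts on $\alpha$ by a character. Its fixed field $K'$ is finite over $K$ and does not depend on $\alpha$. The field $\Omega$ is spanned over $K'$ by the eigenvectors $\gamma\in\Gamma_{\rm div}$, so one of them has the same character as $\alpha$. Thus $\alpha=\beta\gamma$ with $\beta\in K'$.

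We finish with an argument due to Rémond (see [Po, Corollary 2.3]). Since $K'=k'(\mu)$ for a number field $k'$, [AZ] gives $c'>0$ such that $h\ge c'$ on $K'^*\setminus\mu$. Choose an integer $Q\geq2$ with $\sum_ih(\gamma_i)/Q<c'/2$.

Up to a root of unity, $\gamma=\prod_i\gamma_i^{x_i}$ with $x_i\in\mathbb Q$. By Dirichlet's theorem there is an integer $1\le q\le Q^r$ such that each $qx_i$ is within $1/Q$ of an integer. Hence $\alpha^q=\beta'\gamma'$ with $\beta'\in K'$, $\gamma'\in\Gamma_{\rm div}$ and $h(\gamma')<c'/2$.

If also $c\le c'/(2Q^r)$, then $h(\beta')<c'$. So $\beta'\in\mu$, and $\alpha\in\Gamma_{\rm div}$. ∎

**Proof of Theorem 2.** Enlarge $k$ so that it contains $\Gamma$. Then $\Delta_{\rm div}=\Gamma_{\rm div}$ and $k(\Delta)\subset\Omega$. Choose a finite set $S$ such that every prime $\ell\notin S$ has the following properties:

* $\ell\ge1093$, and $\ell$ is unramified in $k$;
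* the elements of $\Gamma$ are units at all places above $\ell$;
* the $\ell$-torsion subgroup of $\Delta/\Gamma$ is cyclic.

Let $\alpha\in k(\Delta)^*$ with $h(\alpha)\le1/125$. Then $\alpha\in k(\Delta')$ for a group $\Gamma\subset\Delta'\subset\Delta$ with $\Delta'/\Gamma$ finite.

Let $\ell\notin S$. The $\ell$-primary part of $\Delta'/\Gamma$ is cyclic, generated by the class of some $t$. Let $\Delta''/\Gamma$ be the prime-to-$\ell$ part, and put $k''=k(\Delta'')$. Then $k''\subset k(\Gamma^{1/N})$ for some $N$ prime to $\ell$. So $\ell$ is unramified in $k''$, and $A_\ell$ fixes $k''(\mu)$.

Since $\alpha\in k''(t)$, Proposition 12 gives $\alpha\in k''(\mu)^*t^{\mathbb Z}$. Here it is essential that the constant in that proposition does not depend on the base field. Hence $A_\ell$ fixes $\alpha$ modulo torsion. Lemma 14 completes the proof. ∎

**Proof of Theorem 4.** In both cases $\alpha=\sum_jb_j\delta_j$ with $b_j\in K$ and $\delta_j\in\Gamma_{\rm div}$. Each $\sigma\in A_\ell$ multiplies each term by a root of unity of $\ell$-power order.

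In case (a), we may take $b_j\in\mathcal O_K$. Let $S$ be the finite set of primes below the finite places where some element of $\Gamma$ is not a unit. For $\ell\notin S$ all terms are integral above $\ell$, so Proposition 9(a) applies when $h(\alpha)<c_0$.

In case (b), let $S$ be the finite set of primes with $\lambda^2\log\ell>c_0\ell/2$. For $\ell\notin S$, Proposition 9(b) applies when $h(\alpha)<c_0/4$.

In either case, $A_\ell$ fixes $\alpha$ modulo torsion for every $\ell\notin S$, and Lemma 14 completes the proof. ∎
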